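\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{THM}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\hol}{\mathrm{hol}}

\begin{document}
\title{The geodesics of a generic complete intersection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 37F75, 53C22; Secondary: 14M10, 16S32, 37J30.}
\keywords{geodesic flow, invariant variety, holonomy, simple $\mathcal D$-module.}

\begin{abstract}
We prove that every geodesic of a very generic $n$-dimensional hypersurface of degree at least $2n$
in Euclidean space, $n\ge2$, is Zariski dense in its energy level. The bound is sharp, and we find the sharp
bound for complete intersections as well. As an application, the Laplacians of these varieties yield simple
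non-holonomic $\mathcal D$-modules.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Geodesics}
Fix integers $n\ge 2$, $k\ge1$ and $d_1,\ldots,d_k\ge2$, and set
\[
N=n+k,\qquad e=\sum_{i=1}^k(d_i-1).
\]
Let $\langle\cdot,\cdot\rangle$ be the standard bilinear form on $\C^N$, and let $\mathcal S$ be the space of
$k$-tuples $F=(F_1,\ldots,F_k)$ of polynomials on $\C^N$ with $\deg F_i\le d_i$. A point $p$ of $\{F=0\}$ is
{\bf ordinary} if for every $t$ the vectors $\nabla F_i(p)$ with $d_i\le t$ have invertible Gram matrix.
When the degrees are equal, for instance for a hypersurface, this just says that the gradients are independent and the
induced metric is non-degenerate at $p$. When $F$ and $p$ are real, it just says that the gradients are independent.
The ordinary points form a smooth affine variety $X_F$ of dimension $n$.

\smallskip

A {\bf geodesic} of $X_F$ is a non-constant germ of holomorphic curve $p(t)$ in $X_F$ whose acceleration is normal to $X_F$.
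After a rescaling of time, $(p(t),\dot p(t))$ is a trajectory of the geodesic vector field on one of the two {\bf energy levels}
\[
E^\iota_F=\{(p,v)\in TX_F \ :\ v\neq0,\ \langle v,v\rangle=\iota\},\qquad \iota\in\{0,1\}.
\]
Both are smooth of dimension $2n-1$. We call the geodesic {\bf dense} if this trajectory is Zariski dense in $E^\iota_F$.
All geodesics are dense exactly when the energy levels contain no non-empty proper invariant algebraic subvariety.

\begin{THM}\label{T:1}
For a very generic $F\in\mathcal S$ the following are equivalent.
\begin{enumerate}
\item[(a)] $e\ge 2n-1$.
\item[(b)] Every geodesic of $X_F$ is dense.
\item[(c)] No geodesic of $X_F$ is contained in an algebraic curve.
\end{enumerate}
For hypersurfaces of degree $d$, condition {\rm (a)} reads $d\ge 2n$.
\end{THM}

Here and below, $F$ is \emph{very generic} if its coefficients are algebraically independent over $\Q$. Such an $F$ belongs to
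every dense constructible subset of $\mathcal S$ defined over $\Q$. Lebesgue almost every real $F$ is very generic. Thus, on
almost every surface of degree $d\ge4$ in $\mathbb R^3$, a polynomial which vanishes on a single geodesic arc vanishes on the
whole surface.

When $e\le 2n-2$ the variety contains straight lines, and these are geodesics. We do not determine whether other
geodesics can fail to be dense in that range, as they do on quadrics.

\subsection{Earlier work}
Jacobi showed that the geodesic flow of a quadric is integrable, with rational first integrals. Whether other algebraic
surfaces have such integrals was discussed by Riemann and Darboux; see Kozlov \cite{K}, who gives topological
obstructions. Waters \cite{W} solved a problem of Kozlov by proving non-integrability for the surface $xyz=1$, using the
variational equation along a planar geodesic. Jaoui \cite{J1} showed that for compact real algebraic manifolds of negative
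curvature the geodesic equation is generically orthogonal to the constants, and so has no rational first integral on its unit energy level. See also the
recent preprint \cite{KMP} on geodesics of algebraic varieties.

The absence of first integrals implies that \emph{most} geodesics are dense. It says nothing about a given one, a closed
geodesic for instance, and the density of individual geodesics appears as a hypothesis in the main corollary of \cite{J2}.
To our knowledge, even statement (c) was not known for surfaces in three-space.

\smallskip

The model for a statement about \emph{all} trajectories is Jouanolou's Theorem \cite{Jo}, extended to higher dimensions in
\cite{Lu,CP}: a very generic foliation by curves of large degree has only Zariski dense leaves. These results
concern complete linear systems of vector fields, and their proofs rely on singular points with generic eigenvalues. Geodesic
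fields are Hamiltonian, depend on far fewer parameters, and have no zeros on $E^\iota_F$.

Our proof flattens $X_F$ onto one of its tangent spaces and studies the holonomy of the limit of a geodesic.
Ziglin \cite{Z} used the holonomy of one leaf to constrain first integrals, and Pereira \cite[\S5]{P} used the Zariski closure
of the linear holonomy to constrain invariant subvarieties. The holonomy maps here are close to the identity. Their first
variation is given by integrals of Poincar\'e--Pontryagin--Melnikov type, and their iterates converge to flows, a device
familiar from \cite{LR}. We then bound the codimension of a bad locus in a space of pointed complete intersections, as
Riedl and Yang \cite{RY} do, by other means, in problems of hyperbolicity.

\subsection{Differential operators}
Bernstein and Lunts \cite{BL} showed that the scarcity of invariant subvarieties for the Hamiltonian flow of a symbol can
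force a differential operator to generate a maximal left ideal. They applied this to generic elements of the second Weyl algebra;
see also \cite{Lu,P}. Theorem \ref{T:1} gives such a result for a geometric operator. Let $\mathcal D$ be the ring of algebraic
differential operators on $X_F$, and let $\Delta\in\mathcal D$ be the Laplace--Beltrami operator.

\begin{THM}\label{T:2}
Suppose $e\ge2n-1$. Let $F$ be very generic, and let $\lambda\in\C$ be transcendental over the field generated by the
coefficients of $F$. Then $\mathcal D(\Delta-\lambda)$ is a maximal left ideal of $\mathcal D$.
\end{THM}

Hence, for all but countably many $\lambda$, a non-zero local solution of $\Delta\varphi=\lambda\varphi$ satisfies no linear
differential equation with rational coefficients other than the consequences of this one. In particular it is not holonomic.

\section{Pointed varieties and flattening}

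\subsection{Energy levels}

\begin{lemma}\label{L:irr}
If $F$ is very generic then $X_F$, $E^0_F$ and $E^1_F$ are irreducible.
\end{lemma}
\begin{proof}
For $X_F$ this is Bertini's Theorem. The smooth map $E^\iota_F\to X_F$ has irreducible fibers unless $n=2$ and $\iota=0$.
In that case $E^0_F$ is irreducible provided the discriminant of the metric is not a square in $\C(X_F)$. Near a point where
the $\nabla F_i$ are independent, this discriminant is a unit times their Gram determinant. For
$F=(p_2-p_1^2,p_3,\ldots,p_{k+1})$ the Gram determinant is $1+4p_1^2$, which has a simple zero on $\{F=0\}$. The existence of
such a zero is a constructible condition which persists under small perturbations. So it holds for very generic $F$.
\end{proof}

\subsection{Pointed varieties}
Fix $\iota\in\{0,1\}$ and put $m=n-1$. Choose linear coordinates $(x,z)\in\C^n\times\C^k$, with $x=(s,y_1,\ldots,y_m)$, in which
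the quadratic form of $\C^N$ is $q(x)+\sum z_i^2$, where
\[
q=\begin{cases}
s^2+y_1^2+\cdots+y_m^2 & \text{if }\iota=1,\\
2sy_m+y_1^2+\cdots+y_{m-1}^2 & \text{if }\iota=0.
\end{cases}
\]
Let $A\subset\mathcal S$ be the affine space of those $F$ with $F_i=z_i+(\text{terms of degree}\ge2)$ for all $i$. We call the point
$F=z$ the {\bf vertex} of $A$. For every $F\in A$ the point $o=(0,\partial_s)$ belongs to $E^\iota_F$.

By the degree of a locally closed subvariety of $T\C^N=\C^{2N}$ we mean the degree of its closure in $\mathbb P^{2N}$.

\begin{lemma}\label{L:cone}
Suppose that, for some very generic $F^*$, the variety $E^\iota_{F^*}$ contains an irreducible invariant subvariety of
codimension $c$ and degree $\delta$. Let $Z$ be the set of $F\in A$ such that $o$ lies in an irreducible invariant subvariety of
$E^\iota_F$ of codimension $c$ and degree $\delta$. Then $Z$ is constructible, and its closure has an irreducible component $Z_1$
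which contains the vertex and has codimension at most $c$ in $A$.
\end{lemma}
\begin{proof}
Let $\mathcal E=\{(F,p,v):(p,v)\in E^\iota_F\}$. Let $\Sigma\subset\mathcal E$ be the set where $(p,v)$ lies in an irreducible
invariant subvariety of $E^\iota_F$ of codimension $c$ and degree $\delta$. Varieties of given dimension and degree are
parametrized by a Chow variety, and invariance means tangency at the smooth points. Hence $\Sigma$ is constructible and defined
over $\Q$. Its image in $\mathcal S$ contains $F^*$, and is therefore dense. Its non-empty fibers have dimension at least $2n-1-c$.
Thus $\dim\Sigma\ge\dim\mathcal E-c$.

Consider the group generated by the affine isometries of $\C^N$ and by the substitutions $F\mapsto TF$, where
$T\in GL(k,\C)$ and $T_{ij}=0$ for $d_j>d_i$. It acts on $\mathcal E$ preserving $\Sigma$, and the map
\[
(F,p,v)\longmapsto(p,v,\nabla F_1(p),\ldots,\nabla F_k(p))
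\]
is equivariant. The group is transitive on the image of this map. Indeed, since $p$ is ordinary, the Gram--Schmidt process gives
a $T$ which makes the gradients orthonormal. Witt's Theorem then moves the tuple to
$(0,\partial_s,\partial_{z_1},\ldots,\partial_{z_k})$. The fiber over this tuple is $A$. It follows that $Z=\Sigma\cap A$ has
codimension at most $c$ in $A$.

Finally, $Z$ is invariant under the dilations $F\mapsto t^{-1}F(t\,\cdot)$, $t\in\C^*$, because the linear map
$(p,v)\mapsto(t^{-1}p,v)$ takes trajectories to reparametrized trajectories. Each component of $\overline Z$ is then invariant too.
Letting $t\to0$ shows that it contains the vertex.
\end{proof}

\subsection{Flattening}\label{SS:flat}
For $F\in A$ and $\eta\in\C^*$ set
\[
F^\eta(x,z)=\eta^{-1}F(x,\eta z).
\]
The map $F\mapsto F^\eta$ is an automorphism of $A$ which fixes the vertex. The map $(x,z)\mapsto(x,\eta z)$ takes $\{F^\eta=0\}$ to
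$\{F=0\}$, fixes $o$, and pulls the Euclidean metric back to
\[
g_\eps=q(dx)+\eps\sum dz_i^2,\qquad\eps=\eta^2 .
\]

\begin{prop}\label{P:Z0}
Under the hypothesis of Lemma \ref{L:cone} there is a closed subset $Z_0\subset A$ which contains the vertex, has pure codimension
at most $c$, and has the following property.
\begin{enumerate}
\item[$(*)$] For each $F\in Z_0$ there are sequences $F_\nu\to F$ in $A$ and $\eps_\nu\to0$ in $\C^*$ such that the trajectory
through $o$ of the geodesic field of $(\{F_\nu=0\},g_{\eps_\nu})$ lies in an irreducible closed subvariety $Y_\nu\subset\C^{2N}$ of
dimension $2m+1-c$ and degree $\delta$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\mathcal Z\subset\C\times A$ be the closure of the constructible set
$\{(\eta,F^\eta):\eta\ne0,\ F\in Z\cap Z_1\}$. It is irreducible of dimension $\dim Z_1+1$, and it contains
$\C\times\{\text{vertex}\}$. Its fiber $Z_0$ over $\eta=0$ therefore contains the vertex and has pure dimension $\dim Z_1$.
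Property $(*)$ holds because the Zariski closure of a constructible set is also its Euclidean closure.
\end{proof}

\subsection{The limit curve}\label{SS:curve}
Let $V$ be the space of $k$-tuples of polynomials in $(s,z)$ which vanish at the origin and whose $i$-th entry has degree at most
$d_i-1$. Each $F\in A$ has an expansion
\[
F=f(s,z)+\sum_{j=1}^m y_j\,G_j(s,z)+O(|y|^2),\qquad G_j\in V.
\]
Let $f_z$ be the matrix $(\partial f_i/\partial z_j)$. Let $C$ be the connected component through the origin of
$\{f=0,\ \det f_z\neq0\}\subset\C^{1+k}$. This is a smooth affine curve on which $s$ is everywhere a local coordinate.
Write $z',z''$ for the derivatives of $z$ with respect to $s$ along $C$. We will use the regular $1$-forms
\[
\omega(G)=\langle z'',f_z^{-1}G\rangle\,ds\quad(G\in V),\qquad\theta=\langle z',z'\rangle\,ds .
\]
To $F$ we attach the following list of $2m$ forms on $C$:
\begin{equation}\label{E:list}
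\begin{array}{ll}
\omega(G_1),\ldots,\omega(G_m),\ s\,\omega(G_1),\ldots,s\,\omega(G_{m-1}),\ s\,\omega(G_m)&\text{if }\iota=1,\\[2pt]
\omega(G_1),\ldots,\omega(G_m),\ s\,\omega(G_1),\ldots,s\,\omega(G_{m-1}),\ \theta&\text{if }\iota=0.
\end{array}
\end{equation}
Let $K(F)\subset\C^{2m}$ be the space of linear relations among their classes in $H^1(C,\C)$. Proposition \ref{P:periods} will show
that $\dim K(F)\ge c$ for every $F\in Z_0$.

\section{Warm-up: algebraic geodesics on surfaces}

Granting Proposition \ref{P:periods}, we show here that a very generic surface of degree $d\ge4$ in $\C^3$ has no algebraic geodesic
of unit speed. This is the simplest case of the count made in Section \ref{S:crit}.

\subsection{A residue computation}
We state the lemma in the generality needed later.

\begin{lemma}\label{L:res}
Let $S(\tau)=\tau+O(\tau^2)$ be a polynomial of degree $g$, with $2\le g\le d$, and let $\sigma=S'$. Let $L\subset\C[\tau]$ be spanned by
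the products $\tau^iS^j$ with $1\le i+j\le d-1$. For $(a,b)\ne(0,0)$ consider the linear map which sends $G\in L$ to the residues of
\[
(a+bS)\,G\,\frac{\sigma'}{\sigma^3}\,d\tau
\]
at the distinct roots of $\sigma$. This map is surjective if $b=0$ or $g=2$. In all cases its image has codimension at most one.
\end{lemma}
\begin{proof}
The space $L$ contains $\tau,\ldots,\tau^{g-1}$ and $S,\tau S,\ldots,\tau^{g-2}S$. Hence it contains every polynomial of degree at most
$2g-2$ which vanishes at $0$.

Suppose $b=0$. Integration by parts shows that $G\sigma'\sigma^{-3}d\tau$ has the same residues as $\frac12G'\sigma^{-2}d\tau$.
Given a root $\tau_0$ of $\sigma$, we can choose $G\in L$ with $G'=\sigma^2/(\tau-\tau_0)$. This gives a non-zero residue at $\tau_0$ and at
no other root, so the map is surjective.

Suppose $g=2$ and $b\neq0$. The residue at the unique root $\tau_0$ is a non-zero multiple of the second derivative of $(a+bS)G$ at
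$\tau_0$. For $G=\tau$ this derivative is $b\,\tau_0S''\ne0$.

Suppose finally $g\ge3$. At a root of $\sigma$ of multiplicity $\mu$, the function $\sigma'/\sigma^3$ has a pole of order $2\mu+1$, and $a+bS$
vanishes to order $0$ or $\mu+1$. So their product has a pole at each root, and the orders of these poles add up to at most $3g-3$.
Let $U$ be the space of polynomials of degree at most $3g-3$ which vanish at $0$. Since $\sigma(0)\ne0$, Hermite interpolation shows that
elements of $U$ produce arbitrary residues. Now $L$ also contains $S^2,\tau S^2,\ldots,\tau^{g-3}S^2$. So $L\cap U$ has elements of every degree from $1$ to $3g-3$, except
possibly $2g-1$. Thus $L\cap U$ has codimension at most one in $U$.
\end{proof}

\subsection{Counting parameters}\label{SS:warm}
Let $n=2$, $k=1$ and $\iota=1$. An algebraic geodesic gives an invariant curve in $E^1_F$, so $c=2$. Consider the family of equations
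\[
F=z-P(s+z)+y\,G(s,z),
\]
where $G\in V$ and $P(\tau)=O(\tau^2)$ is a polynomial of degree at most $d$. This family has dimension $d-1+\dim V$ and contains the vertex. Hence it meets
$Z_0$ in a set $Z'$ of dimension at least $d-3+\dim V$.

The curve $C$ is parametrized by $\tau=s+z$, with $s=S(\tau)=\tau-P(\tau)$. If $\sigma=S'$ then, on $C$,
\begin{equation}\label{E:tilt}
f_z=\sigma,\quad ds=\sigma\,d\tau,\quad \frac{dz}{ds}=\frac{1-\sigma}{\sigma},\quad \frac{d^2z}{ds^2}=-\frac{\sigma'}{\sigma^3},\quad
\omega(G)=-G\,\frac{\sigma'}{\sigma^3}\,d\tau .
\end{equation}
For $F\in Z'$ we have $K(F)=\C^2$, so $\omega(G)$ has no residues. If $\sigma$ has $r$ distinct roots, this imposes $r$ independent linear conditions on $G$, by
Lemma \ref{L:res}. Since $\sigma(0)=1$, the polynomials $\sigma$ with $r$ distinct roots depend on $r$ parameters.
Therefore $\dim Z'\le\dim V$, which forces $d\le3$.

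\subsection{What the general case requires}
Two new difficulties appear.
\begin{enumerate}
\item An invariant subvariety of small codimension gives only a few relations among the forms (\ref{E:list}), and their coefficients may vary with $F$.
\item For $k>1$ the curve $C$ is a component of a fiber product, and poles coming from different factors can collide.
\end{enumerate}
We will count the relations together with the equations, and we will use the critical values of $S$ in place of its critical points.

\section{Flattening versus holonomy}

In this section we fix $F\in A$ and a loop $\gamma$ in $C$ based at the origin. We regard $C$ as a curve in $\{y=0\}\subset\C^N$.

\subsection{The geodesic equation}
Let $(\tilde F,\eps)\in A\times\C$ be close to $(F,0)$. Along $\gamma$, the variety $\{\tilde F=0\}$ is the graph $z=h(x)$ of a multivalued function. This function depends
holomorphically on $\tilde F$ and comes back to its initial branch at the end of $\gamma$. Let $\nabla$ now denote the gradient with respect to $q$, and
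let $\Gamma$ be the Gram matrix of the $\nabla h_i$.

For $\eps\ne0$, the vectors $g_\eps$-normal to the graph are $(-\eps\sum\mu_i\nabla h_i,\ \mu)$, with $\mu\in\C^k$. A curve on the graph satisfies
$\ddot z=D^2h(\dot x,\dot x)+Dh\,\ddot x$. So the geodesic equation is
\begin{equation}\label{E:geo}
\ddot x=\eps R,\qquad R=-\sum_i\mu_i\nabla h_i,\qquad\mu=(I+\eps\Gamma)^{-1}D^2h(\dot x,\dot x).
\end{equation}
Note that $R$ remains holomorphic at $\eps=0$.

Put $v=\dot x=(v_s,v_y)$ and $u=y-s\,v_y/v_s$. For $v$ near $\partial_s$ we can take $s$ as the independent variable, and (\ref{E:geo}) becomes
\begin{equation}\label{E:slow}
\frac{du}{ds}=-\eps s\,\frac{v_sR_y-R_sv_y}{v_s^3},\qquad\frac{dv}{ds}=\eps\,\frac{R}{v_s}.
\end{equation}

\subsection{First variation of the holonomy}
We use $w=(u,v)\in\C^{2n-1}$ as coordinates on the transversal $\{s=0\}$, and we still write $o$ for the point $(0,\partial_s)$. Integrating
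(\ref{E:slow}) along $\gamma$ gives the holonomy map of this transversal. It is the identity when $\eps=0$, so it has the form
\begin{equation}\label{E:hol}
\hol_\gamma(w)=w+\eps\,M_\gamma(w,\tilde F,\eps),
\end{equation}
with $M_\gamma$ holomorphic on a neighborhood of $(o,F,0)$.

\begin{lemma}\label{L:span}
As $\gamma$ varies, the vectors $M_\gamma(o,F,0)$ span a space of dimension $2m-\dim K(F)$.
\end{lemma}
\begin{proof}
By (\ref{E:geo}) and (\ref{E:slow}),
\[
M_\gamma(o,F,0)=\Bigl(-\int_\gamma sR_y\,ds,\ \int_\gamma R\,ds\Bigr),\qquad\text{where }R=-\sum_iz_i''\,\nabla h_i\ \text{ on }C.
\]
On $C$ we have $\partial_sh=z'$ and $\partial_{y_j}h=-f_z^{-1}G_j$.

If $\iota=1$ then $R_{y_j}ds=\omega(G_j)$ for all $j$, while $R_s\,ds=-\frac12d\langle z',z'\rangle$ is exact.

If $\iota=0$, the $s$-component of $\nabla h_i$ is $\partial_{y_m}h_i$ and its $y_m$-component is $\partial_sh_i$. Hence $R_{y_j}ds=\omega(G_j)$ for $j<m$, and
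$R_s\,ds=\omega(G_m)$. The form $R_{y_m}ds=-\frac12d\langle z',z'\rangle$ is exact, and $sR_{y_m}ds$ is cohomologous to $\frac12\theta$.

In both cases one component of $M_\gamma(o,F,0)$ vanishes. The other $2m$ are, up to order and non-zero constant factors, the periods along $\gamma$ of the
forms (\ref{E:list}). The lemma follows.
\end{proof}

\section{From invariant subvarieties to vanishing periods}

\begin{prop}\label{P:periods}
If $F\in Z_0$ then $\dim K(F)\ge c$.
\end{prop}
\begin{proof}
Suppose not, and put $j=2m+1-c$. By Lemma \ref{L:span} there are loops $\gamma_1,\ldots,\gamma_j$ such that the vectors $M_{\gamma_i}(o,F,0)$ are
linearly independent. Choose a linear map $\pi:\C^{2n-1}\to\C^j$ which sends them to a basis.

Take $F_\nu$, $\eps_\nu$ and $Y_\nu$ as in property $(*)$ of Proposition \ref{P:Z0}. The function $s$ is not constant on $Y_\nu$. So $Y_\nu\cap\{s=0\}$ has
dimension $j-1$ and degree at most $\delta$. On $\{s=0\}$ the coordinates $w=(y,\dot x)$ are linear functions. Hence the image of
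$Y_\nu\cap\{s=0\}$ under $\pi\circ w$ lies in the zero set of a non-zero polynomial $Q_\nu$ on $\C^j$ of degree at most $\delta$. After normalizing the $Q_\nu$ and passing to a
subsequence, we can assume that
\[
Q_\nu\to Q\ne0\qquad\text{and}\qquad\eps_\nu/|\eps_\nu|\to\zeta\in\C^*.
\]

Let $h_{i,\nu}$ be the holonomy along $\gamma_i$ for the parameters $(F_\nu,\eps_\nu)$. By (\ref{E:hol}),
\[
h_{i,\nu}(w)=w+|\eps_\nu|\bigl(\zeta M_{\gamma_i}(w,F,0)+r_{i,\nu}(w)\bigr),
\]
where $r_{i,\nu}\to0$ uniformly on a fixed neighborhood of $o$. This is one step, of length $|\eps_\nu|$, of Euler's method for the vector field
$\zeta M_{\gamma_i}(\cdot,F,0)$. Let $\varphi_i^t$ be the flow of that field. For small $t\ge0$ the iterates $h_{i,\nu}^{\lfloor t/|\eps_\nu|\rfloor}$ therefore converge to $\varphi_i^t$,
uniformly near $o$.

For small $t_1,\ldots,t_j\ge0$, the point
\[
h_{1,\nu}^{\lfloor t_1/|\eps_\nu|\rfloor}\circ\cdots\circ h_{j,\nu}^{\lfloor t_j/|\eps_\nu|\rfloor}(o)
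\]
lies on the analytic continuation of the trajectory through $o$. That continuation stays in $Y_\nu$, so $Q_\nu\circ\pi$ vanishes at this point. In the limit,
$Q$ vanishes at
\[
\Phi(t)=\pi\bigl(\varphi_1^{t_1}\circ\cdots\circ\varphi_j^{t_j}(o)\bigr)
\]
for all small $t\in\mathbb R_{\ge0}^j$. As $\Phi$ is holomorphic, $Q\circ\Phi$ vanishes on a neighborhood of $0\in\C^j$. But $D\Phi(0)$ is invertible by the choice of
$\pi$. Thus $Q=0$, a contradiction.
\end{proof}

\section{From vanishing periods to critical values}\label{S:crit}

\subsection{A family through the vertex}
Let $\mathcal P\simeq\C^e$ be the space of $k$-tuples $P=(P_1,\ldots,P_k)$ of polynomials in one variable with $P_i(\tau)=O(\tau^2)$ and $\deg P_i\le d_i$. Define
$\Psi:\mathcal P\times V^m\to A$ by
\[
\Psi(P,G_1,\ldots,G_m)=f+\sum_jy_jG_j,\qquad f_i=z_i-P_i(s+z_i).
\]
Then $\Psi(0)$ is the vertex, and the curve $C$ depends only on $P$.

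Put $S_i(\tau)=\tau-P_i(\tau)$ and $\sigma_i=S_i'$. Let $B_i\subset\C$ be the set of critical values of $S_i$. Let $r(P)$ be the cardinality of
$B=B_1\cup\cdots\cup B_k$.

\begin{lemma}\label{L:strata}
The constructible set $\mathcal P_r=\{P\in\mathcal P:r(P)=r\}$ has dimension at most $r$.
\end{lemma}
\begin{proof}
By Riemann's Existence Theorem there are only finitely many polynomials of bounded degree with critical values in a given finite set, up to affine changes
of the variable. The conditions $S_i(0)=0$ and $S_i'(0)=1$ leave finitely many such changes. So the constructible map $P\mapsto B$, from $\mathcal P_r$ to
$\mathrm{Sym}^r\C$, has finite fibers.
\end{proof}

For $(a,b)\ne(0,0)$ let $\rho(a,b)$ be the rank of the linear map
\[
V\longrightarrow H^1(C,\C),\qquad G\longmapsto[(a+bs)\,\omega(G)].
\]

\begin{lemma}\label{L:rank}
Let $P\in\mathcal P_r$.
\begin{enumerate}
\item We have $\rho(1,0)\ge r$, and $\rho(a,b)\ge r-\lfloor e/2\rfloor$ for all $(a,b)\ne(0,0)$.
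\item If $e\ge3$ and $[\theta]=0$ then $r\le e-2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\overline C$ be the smooth completion of $C$. The function $\tau_i=s+z_i$ satisfies $s=S_i(\tau_i)$, so it defines a non-constant map
$\overline C\to\mathbb P^1$. For a form $\psi$ regular on $C$ and for $t\in B$, let $\mathrm{Res}_t\,\psi$ be the sum of the residues of $\psi$ at the points of $\overline C$ where $s=t$.
This number depends only on $[\psi]$. We obtain a linear map $\mathrm{Res}:H^1(C,\C)\to\C^B$. If $\psi=\tau_i^*\chi$ for a rational form $\chi$ on $\mathbb P^1$, then
\begin{equation}\label{E:trace}
\mathrm{Res}_t\,\psi=\deg(\tau_i)\sum_{S_i(\tau)=t}\mathrm{res}_\tau\,\chi .
\end{equation}

(1) The matrix $f_z$ is diagonal, so (\ref{E:tilt}) applies to each coordinate $z_i$. Consider the elements of $V$ whose only non-zero entry is the $i$-th one, and
for which this entry involves only $s$ and $z_i$. For these, the forms $(a+bs)\,\omega(G)$ are exactly the pull-backs by $\tau_i$ of the forms of
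Lemma \ref{L:res}, with $S=S_i$ and $d=d_i$. (If $\deg S_i=1$ then $B_i$ is empty and the index $i$ can be ignored.) By that lemma and (\ref{E:trace}), their images under $\mathrm{Res}$ fill a subspace of codimension at most one in
$\C^{B_i}$. They fill all of $\C^{B_i}$ if $b=0$ or $\deg S_i=2$. The subspaces $\C^{B_i}$ span $\C^B$, and at most $\lfloor e/2\rfloor$ indices satisfy $d_i\ge3$. This proves (1).

(2) By (\ref{E:tilt}) we have $\theta=\sum_i\tau_i^*\bigl((1-\sigma_i)^2\sigma_i^{-1}d\tau\bigr)$. Together the $\sigma_i$ have at most $e$ roots, counted with multiplicity.
If $r\ge e-1$ then $2r>e$. Hence some $t\in B$ comes from exactly one root of exactly one $\sigma_i$, and this root is simple. Then (\ref{E:trace}) gives
$\mathrm{Res}_t\,\theta\ne0$.
\end{proof}

\subsection{Counting relations}

\begin{prop}\label{P:count}
Suppose $e\ge2m+1$, and let $P\in\mathcal P_r$. Then the algebraic set
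\[
I_P=\bigl\{(G,[\kappa])\in V^m\times\mathbb P^{2m-1}\ :\ \kappa\in K(\Psi(P,G))\bigr\}
\]
has dimension at most $m\dim V+e-r-2$.
\end{prop}
\begin{proof}
Write $\kappa=(\alpha_1,\ldots,\alpha_m,\beta_1,\ldots,\beta_m)$. Put $b_j=\beta_j$, except that $b_m=0$ when $\iota=0$. The condition defining $I_P$ is
\[
\sum_{j=1}^m[(\alpha_j+b_js)\,\omega(G_j)]=\begin{cases}0&\text{if }\iota=1,\\-\beta_m[\theta]&\text{if }\iota=0.\end{cases}
\]
So the fiber of $I_P$ over $[\kappa]$ is empty or is an affine subspace of $V^m$. Its codimension is at least $\rho(\alpha_j,b_j)$ for every non-zero pair
$(\alpha_j,b_j)$.

Call a point $(a:b)\in\mathbb P^1$ \emph{special} if $\rho(a,b)<r$. By Lemma \ref{L:rank} the point $(1:0)$ is not special. Since rank is lower semicontinuous, there are
only finitely many special points. We split $\mathbb P^{2m-1}$ into three constructible sets.

\smallskip

\emph{Some pair $(\alpha_j,b_j)$ is non-zero and not special.} Over this set $I_P$ has dimension at most $m\dim V-r+2m-1$, and $2m-1\le e-2$.

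\smallskip

\emph{Some pair is non-zero, and all the non-zero pairs are special.} Then each $(\alpha_j,\beta_j)$ lies in a fixed finite union of lines through the origin of $\C^2$. This is also true
when $\iota=0$ and $j=m$, because then $\alpha_m=0$. So $[\kappa]$ varies in a set of dimension at most $m-1$. By Lemma \ref{L:rank}, over this set $I_P$ has dimension at most
$m\dim V-r+\lfloor e/2\rfloor+m-1$. This is within the bound, since $e-\lfloor e/2\rfloor\ge m+1$.

\smallskip

\emph{All the pairs are zero.} Then $\iota=0$, and $[\kappa]$ is a single point. Its fiber is empty unless $[\theta]=0$. In that case the fiber is $V^m$, and $r\le e-2$
by Lemma \ref{L:rank}.
\end{proof}

\section{Proof of Theorem \ref{T:1}}

Assume (a), that is, $e\ge2m+1$. Suppose some geodesic of $X_F$ is not dense. The Zariski closure of its trajectory is an irreducible invariant subvariety of
$E^\iota_F$. By Lemma \ref{L:irr} its codimension $c$ satisfies $1\le c\le2m$. Let $Z_0$ be given by Proposition \ref{P:Z0}, and let $Z'=\Psi^{-1}(Z_0)$.
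The set $Z'$ is non-empty, because $Z_0$ contains the vertex. Since $A$ is smooth and $Z_0$ has pure codimension at most $c$,
\begin{equation}\label{E:lower}
\dim Z'\ge m\dim V+e-c .
\end{equation}

Let $P\in\mathcal P_r$, and let $Z'_P\subset V^m$ be the fiber of $Z'$ over $P$. By Proposition \ref{P:periods}, the fibers of $I_P\to V^m$ over the points of $Z'_P$ have
dimension at least $c-1$. Proposition \ref{P:count} then gives
\[
\dim Z'_P\le m\dim V+e-r-c-1 .
\]
By Lemma \ref{L:strata} we get $\dim Z'\le m\dim V+e-c-1$, which contradicts (\ref{E:lower}). Thus (a) implies (b). Clearly (b) implies (c).

\smallskip

Suppose now that $e\le2n-2$, or equivalently that $\sum(d_i+1)\le2(N-1)$. Under this inequality a generic complete intersection of multidegree $(d_1,\ldots,d_k)$ and
dimension $n\ge2$ in $\mathbb P^N$ contains a line \cite[Th\'eor\`eme 2.1]{DM}. Choose a point on that line. After a generic projective transformation the point lies in
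$\C^N$ and is ordinary, and the direction of the line is not isotropic. So the set of $F$ such that $\{F=0\}$ contains a non-isotropic line meeting $X_F$ is dense in
$\mathcal S$. It is constructible and defined over $\Q$, hence it contains every very generic $F$. Such a line is a geodesic, and (c) fails. \qed

\section{The Laplacian}

Let $F$ and $\lambda$ be as in Theorem \ref{T:2}, and write $X=X_F$. We identify $T^*X$ with $TX$ by means of the metric. The principal symbol of $\Delta$ is then
$H=\langle v,v\rangle$, and the derivation $\{H,\cdot\}$ is a constant multiple of the geodesic field. The zero set of an ideal stable under this derivation is a union of
trajectories.

\subsection{Eigenvectors in connections}

\begin{prop}\label{P:conn}
Let $\mathcal M$ be a finite-dimensional vector space over $\C(X)$ with a flat connection. If $\varphi\in\mathcal M$ satisfies $\Delta\varphi=\lambda\varphi$ then $\varphi=0$.
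\end{prop}
\begin{proof}
Suppose $\varphi\ne0$. We will let $\lambda$ tend to infinity along a valuation, and obtain an invariant subvariety of $T^*X$ of dimension $n$.

Let $\Bbbk\subset\C$ be the algebraic closure of the field generated by the coefficients of $F$. Choose \'etale coordinates defined over $\Bbbk$ on an open subset of $X$, with
dual derivations $\partial_1,\ldots,\partial_n$. The connection and $\varphi$ are defined over $K(X)$, for some finitely generated extension $K$ of $\Bbbk(\lambda)$, and we work over this field.

Since $\lambda\notin\Bbbk$, there is a discrete absolute value on $K$, trivial on $\Bbbk$, with $|\lambda|>1$ and with residue field $\Bbbk'$ finitely generated over $\Bbbk$. Extend it to $K(X)$ by
the Gauss norm. The valuation ring $\mathcal O\subset K(X)$ contains $\Bbbk(X)$, is stable under the $\partial_i$, and has residue field $\Bbbk'(X)$. Its maximal ideal $\mathfrak m$ is
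generated by an element of $K$.

Let $L_i=\partial_i^{r_i}+\sum_{j=1}^{r_i}a_{ij}\partial_i^{r_i-j}$ be the monic operator of least order in $K(X)[\partial_i]$ which kills $\varphi$. After a finite extension of $K$ we can
choose $\hbar\in K$ with
\[
|\hbar|^{-1}=\max\bigl\{|\lambda|^{1/2},\ |a_{ij}|^{1/j}\bigr\}>1 .
\]
Let $\mathcal D_\hbar$ be the ring generated by $\mathcal O$ and the operators $\xi_i=\hbar\partial_i$. Its reduction modulo $\mathfrak m$ is $\Bbbk'(X)[\xi_1,\ldots,\xi_n]$, and
$\hbar^{-1}[\cdot,\cdot]$ reduces to the Poisson bracket. It contains $\hbar^2(\Delta-\lambda)$, whose reduction is $H-\mu$ for some $\mu\in\Bbbk'$. It also contains the operators $\hbar^{r_i}L_i$, which are
monic in $\xi_i$. By induction on the order, $\Lambda=\mathcal D_\hbar\varphi$ is therefore a finitely generated $\mathcal O$-module.

Let $\mathfrak a$ be the reduction of the annihilator of $\varphi$ in $\mathcal D_\hbar$. Then
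\[
\Lambda/\mathfrak m\Lambda=\Bbbk'(X)[\xi]/\mathfrak a
\]
is finite-dimensional, and it is non-zero by Nakayama's Lemma. The ideal $\mathfrak a$ contains $H-\mu$. It is stable under $\{H,\cdot\}$, because the commutator of two operators which kill
$\varphi$ also kills $\varphi$.

We claim that some $\xi_i$ is not nilpotent on $\Lambda/\mathfrak m\Lambda$. This is clear if $\mu\neq0$. If $\mu=0$ then $|\hbar^ja_{ij}|=1$ for some $i$ and $j$. The free $\mathcal O$-module $\Lambda_i$ with
basis $\varphi,\xi_i\varphi,\ldots,\xi_i^{r_i-1}\varphi$ is stable under $\xi_i$. On $\Lambda_i/\mathfrak m\Lambda_i$ the characteristic polynomial of $\xi_i$ is the reduction of $\hbar^{r_i}L_i$, so
$\xi_i$ is not nilpotent there. If we had $\xi_i^b\Lambda\subset\mathfrak m\Lambda$, then for large $l$ the Artin--Rees Lemma would give
$\xi_i^{bl}\Lambda_i\subset\Lambda_i\cap\mathfrak m^l\Lambda\subset\mathfrak m\Lambda_i$. This proves the claim.

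Embed $\Bbbk'$ in $\C$ over $\Bbbk$. The closure of the zero set of $\mathfrak a$ is then an invariant closed subset of $T^*X$ of dimension $n$, not contained in the zero section.
Since $n<2n-1$, this contradicts Theorem \ref{T:1}.
\end{proof}

\subsection{Proof of Theorem \ref{T:2}}
Let $J$ be a left ideal which strictly contains $\mathcal D(\Delta-\lambda)$, and let $\mathrm{gr}\,J\subset\C[T^*X]$ be its ideal of principal symbols. If $a\in J$ then
$[\Delta,a]=(\Delta-\lambda)a-a(\Delta-\lambda)\in J$. So $\mathrm{gr}\,J$ is stable under $\{H,\cdot\}$.

The ideal $\mathrm{gr}\,J$ strictly contains $(H)$, which is the radical ideal of the closure of $E^0_F$. Hence its zero set does not contain $E^0_F$. By Theorem \ref{T:1} it does not meet $E^0_F$,
and so it lies in the zero section. Therefore $\mathcal D/J$ is finitely generated over $\C[X]$. As it carries a connection, it is locally free, and it embeds in
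$\mathcal M=\C(X)\otimes\mathcal D/J$. The class $\varphi$ of $1$ satisfies $\Delta\varphi=\lambda\varphi$. By Proposition \ref{P:conn} it is zero, that is, $J=\mathcal D$. \qed

\end{document}
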